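\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{esint}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\RCD}{\mathrm{RCD}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\Div}{div}

\title[Lipschitz regularity of $p$-harmonic maps]{Lipschitz Regularity of $p$-harmonic Maps into Spaces with Curvature Bounded Above}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $1<p<\infty$, we prove that $p$-harmonic maps into an arbitrary $\CAT(0)$ space are locally Lipschitz. The domain may be a Riemannian manifold or any $\RCD(K,N)$ space. The same is true for weakly $p$-harmonic maps with small range in a $\CAT(1)$ space. For stationary maps on a Riemannian manifold, and in particular for minimizers, the range may be any ball of radius less than $\pi/2$, which is optimal.
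\end{abstract}

\maketitle

\section{Introduction}

Let $(X,d,\m)$ be an $\RCD(-k,N)$ space with $k\ge0$ and $N<\infty$, let $\Omega\subset X$ be open, and let $1<p<\infty$. The basic example of $X$ is a complete Riemannian manifold of dimension at most $N$ with $\mathrm{Ric}\ge-k$. Limits of such manifolds and finite dimensional Alexandrov spaces are further examples. We consider two kinds of targets $(Y,d_Y)$, indexed by $\kappa\in\{0,1\}$:
\begin{itemize}
\item if $\kappa=0$, then $Y$ is a complete $\CAT(0)$ space;
\item if $\kappa=1$, then $Y=\overline B(P_0,r)$ is a closed ball of radius $r<\pi/2$ in a complete $\CAT(1)$ space.
\end{itemize}
Such a ball is convex and is called \emph{regular}. Other positive curvature bounds reduce to $\kappa=1$ by scaling. We do not assume that $Y$ is locally compact.

A measurable map $u:\Omega\to Y$ with separable range belongs to $W^{1,p}_{loc}(\Omega,Y)$ if the functions $d_Y(u,Q)$, $Q\in Y$, are in $W^{1,p}_{loc}(\Omega)$ and their gradients are dominated by one function in $L^p_{loc}$. At almost every $x$, such a map pulls back the metric of $Y$ to a nonnegative quadratic form $\Pi(x)$, see \eqref{diff} below. Its $p$-energy is
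$$E_p(u)=\frac1p\int|\nabla u|^p\,d\m,\qquad |\nabla u|^2=\tr\Pi .$$
For maps between manifolds this is the usual $p$-energy. We call $u$ \emph{minimizing} if no compactly supported modification has smaller energy.

To write the Euler--Lagrange equation, we put
$$\Phi_Q=\tfrac12d_Y(u,Q)^2\quad\text{if }\kappa=0,\qquad\Phi_Q=1-\cos d_Y(u,Q)\quad\text{if }\kappa=1 .$$
We call $u$ \emph{weakly $p$-harmonic} if
\begin{equation}\label{EL}
-\int|\nabla u|^{p-2}\nabla\Phi_Q\cdot\nabla\eta\,d\m\ \ge\ \int|\nabla u|^p(1-\kappa\Phi_Q)\,\eta\,d\m
\end{equation}
for every $Q\in Y$ and every bounded $0\le\eta\in W^{1,p}$ with compact support in $\Omega$ and $d_Y(u,Q)|\nabla\eta|\in L^p$. Here and below, $|\nabla u|^{p-2}$ is taken to be $0$ where $|\nabla u|=0$. Minimizing maps satisfy \eqref{EL}, see Proposition \ref{minim}. If the target is smooth, so do the weak solutions of the $p$-harmonic map system, by Hessian comparison.

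\medskip

The regularity theory of maps with small range starts with Hildebrandt, Kaul and Widman \cite{HKW}, who showed that weakly harmonic maps into a regular ball of a manifold are smooth. For $p\ne2$ the basic result is Uhlenbeck's theorem \cite{Uh} on Euclidean targets. Fuchs \cite{Fu} treated stationary $p$-harmonic maps into balls of radius less than $\pi/4$. Fardoun and Regbaoui \cite{FR} removed the stationarity assumption for $p\ge2$, in balls whose radius is small in terms of $p$ and an embedding of the target manifold.

For $p=2$ it has long been understood that the gradient bound comes from the curvature inequalities alone, and needs no smooth structure. Lipschitz regularity is due to Gromov and Schoen \cite{GS} and Korevaar and Schoen \cite{KS} for $\CAT(0)$ targets, and to Serbinowski \cite{Se} for regular balls in $\CAT(1)$ spaces, see also \cite{B+}. On singular domains, H\"older continuity was obtained by Jost \cite{Jo} and Lin \cite{Li}. Lipschitz continuity was then proved by Zhang and Zhu \cite{ZZ} on Alexandrov spaces (see \cite{ZZZ} for $\kappa=1$), and by Gigli \cite{Gi2} and Mondino and Semola \cite{MS} on $\RCD$ spaces.

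Much less is known for $p\ne2$. Guo and Xiang \cite{GX} proved H\"older continuity of minimizing maps from a Riemannian manifold into a compact subset of a $\CAT(0)$ space, for $p\ge2$. On $\RCD$ spaces, Benatti and Violo \cite{BV} proved Lipschitz regularity of real valued $p$-harmonic functions, for $p$ in an interval that depends on the space.

In this paper we obtain Lipschitz regularity for all exponents, with both the domain and the target allowed to be singular.

\begin{theo}\label{T1}
Let $1<p<\infty$. There is $r_0=r_0(p,N)>0$ with the following property. Let $X$ be an $\RCD(-k,N)$ space, and let $Y$ be a complete $\CAT(0)$ space or a closed ball of radius $r\le r_0$ in a complete $\CAT(1)$ space. Then every weakly $p$-harmonic map $u\in W^{1,p}_{loc}(\Omega,Y)$ is locally Lipschitz. For every ball $B_{4R}\Subset\Omega$,
\begin{equation}\label{main}
\|\nabla u\|_{L^\infty(B_R)}\le C\Big(\fint_{B_{2R}}|\nabla u|^p\Big)^{1/p}\le\frac{C'}R\,\inf_{Q\in Y}\Big(\fint_{B_{4R}}d_Y(u,Q)^p\Big)^{1/p},
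\end{equation}
where $C$ and $C'$ depend only on $p$, $N$ and $kR^2$.
\end{theo}

To our knowledge, for $p\neq2$ this is new even for minimizers on a Euclidean ball. Letting $R\to\infty$ gives a Liouville theorem.

\begin{cor}
A weakly $p$-harmonic map of sublinear growth from an $\RCD(0,N)$ space to a complete $\CAT(0)$ space is constant.
\end{cor}

On a Riemannian manifold we call $u$ \emph{stationary} if it is weakly $p$-harmonic and is also critical for $E_p$ under compactly supported flows of the domain. For these maps we reach the radius of \cite{HKW}.

\begin{theo}\label{T2}
Let $M$ be a Riemannian manifold, let $1<p<\infty$, and let $Y$ be a closed ball of radius $r<\pi/2$ in a complete $\CAT(1)$ space. Then every stationary $p$-harmonic map $u:M\to Y$, and in particular every minimizing map, is locally Lipschitz.
\end{theo}

The bound $\pi/2$ is optimal. For $p<m$, the map $x\mapsto(x/|x|,0)$ from the unit ball of $\R^m$ to a closed hemisphere is stationary and discontinuous; see \cite{Ho} for its minimality in high dimensions. We do not determine the best $r_0$ in Theorem \ref{T1}. We also point out that, for $p\ne2$, the $p$-energy defined in \cite{KS} differs from $E_p$ already for Euclidean targets. It is not considered here.

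\medskip

As in \cite{Uh}, the aim is to show that a power of $|\nabla u|$ is a subsolution of a uniformly elliptic equation. Since there is no system to differentiate, we apply \eqref{EL} at $x$ with $Q=u(y)$ and at $y$ with $Q=u(x)$, and integrate the sum against the heat kernel. This takes the place of the comparison of $u$ with its translates in \cite{KS}. The mixed derivatives that appear are controlled by a $1$-Lipschitz map from the target to $\R^{n+1}$, attached to almost every point of the domain. Heat kernel averages of $d_Y(u(x),u(y))^2$ are familiar as approximate energies, see \cite{Jo,St}. The curvature term is absorbed by a version of the stability inequality of \cite[Proposition 2.1]{FR}.

Section 2 contains the proof of Theorem \ref{T1}. In Section 3 we derive \eqref{EL} for minimizers and deduce Theorem \ref{T2} from Theorem \ref{T1}.

\section{Regularity of $p$-harmonic maps with small range}

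We first list the facts about $X$ that will be used. Let $n$ be its essential dimension \cite{BS}. We fix a measurable orthonormal frame, so that gradients take values in $\R^n$. For vector valued functions, $\nabla$ denotes the Jacobian matrix. For matrices, $A:B$ and $|A|$ are the Hilbert--Schmidt product and norm. Throughout,
$$g=|\nabla u|,\qquad\rho=g^{p-2},\qquad V=g^{p/2}.$$

\smallskip
\noindent(a) The space $X$ is locally doubling and supports a local $(1,1)$-Poincar\'e inequality \cite{Ra}. Hence Sobolev inequalities hold on balls with the dimension $N_*=\max(N,3)$. Moreover, for a Sobolev map $u$ on $X$ and a.e.\ $x,y$ with $C_0d(x,y)\le R\le1$,
\begin{equation}\label{haj}
d_Y(u(x),u(y))\le C_0\,d(x,y)\big(\cM_Rg(x)+\cM_Rg(y)\big),
\end{equation}
where $\cM_R$ is the centered maximal function over radii at most $R$, see \cite{HKST}.

\smallskip
\noindent(b) Almost all of $X$ is covered by countably many disjoint measurable sets $U$, each with a boundedly supported Lipschitz map $\psi:X\to\R^n$ which is nearly isometric on $U$ \cite{MN,GT}. For a.e.\ $x\in U$ put
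$$[y-x]=\nabla\psi(x)^{-1}\big(\psi(y)-\psi(x)\big),$$
so that $|[y-x]|\le C(n)\,d(x,y)$. A Sobolev function $\varphi$ and a Sobolev map $u$ satisfy, at a.e.\ $x$,
\begin{equation}\label{diff}
\begin{aligned}
\varphi(y)-\varphi(x)&=\nabla\varphi(x)\cdot[y-x]+o(d(x,y)),\\
d_Y(u(x),u(y))&=\big|\Pi(x)^{1/2}[y-x]\big|+o(d(x,y)),
\end{aligned}
\end{equation}
as $y\to x$ outside a set of density zero at $x$ \cite{Ch,GT}. The metric differential comes from a quadratic form because of the upper curvature bound \cite{KS,GT}. It follows that $|\nabla(F\circ u)\xi|\le\lip F(u)\,|\Pi^{1/2}\xi|$ for locally Lipschitz $F$, where $\lip F$ is the pointwise Lipschitz constant. Also, with $Q$ running through a countable dense subset of the range,
\begin{equation}\label{sup}
|\Pi^{1/2}\xi|=\sup_Q\ \xi\cdot\nabla d_Y(u,Q)\qquad\text{a.e., for all }\xi\in\R^n .
\end{equation}
To see this, differentiate $d_Y(u(x),u(y))=\sup_Q\big(d_Y(u(y),Q)-d_Y(u(x),Q)\big)$ along lines in a chart.

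\smallskip
\noindent(c) Let $H_t=e^{t\Delta}$ be the heat semigroup and $h_t$ its kernel. For $t\le1$, by \cite{JLZ},
$$h_t(x,y)+\sqrt t\,|\nabla_yh_t(x,y)|\le\frac{Ce^{-d(x,y)^2/5t}}{\m(B_{\sqrt t}(x))},$$
and $h_t(x,y)\ge c/\m(B_{\sqrt t}(x))$ if $d(x,y)\le4\sqrt t$. Double integrals will always be taken with respect to the symmetric measure $d\mu_t=h_t(x,y)\,d\m(x)\,d\m(y)$. Put
$$\cE_t(\varphi)=\iint|\varphi(x)-\varphi(y)|^2=2\langle\varphi,\varphi-H_t\varphi\rangle_{L^2}.$$
By the spectral theorem, $\cE_t(\varphi)/t$ is nonincreasing in $t$, and it is bounded if and only if $\varphi\in W^{1,2}(X)$. The identity $H_t\varphi^2-(H_t\varphi)^2=2\int_0^tH_s|\nabla H_{t-s}\varphi|^2ds$ shows that in this case
\begin{equation}\label{carre}
\frac1{2t}\int|\varphi(y)-\varphi(\cdot)|^2h_t(\cdot,y)\,d\m(y)\longrightarrow|\nabla\varphi|^2\quad\text{in }L^1\text{ as }t\to0 .
\end{equation}
For $t\le 1$, the left side of \eqref{carre} is at least $c\,|\nabla H_t\varphi|^2$ \cite{AGS}.

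\smallskip
\noindent(d) There are $n\times n$ matrices $\tau_t(x,y)=\tau_t(y,x)^T$, of operator norm at most $e^{kt}$, such that
\begin{equation}\label{hodge}
\int\varphi(y)\nabla_xh_t(x,y)\,d\m(y)=\int\tau_t(x,y)\nabla\varphi(y)\,h_t(x,y)\,d\m(y).
\end{equation}
Indeed, the heat flow $\vec H_t$ on $1$-forms is self-adjoint and satisfies $\vec H_t\,d\varphi=dH_t\varphi$ \cite{Gi1}, and $|\vec H_t\omega|\le e^{kt}H_t|\omega|$ \cite{Br}. By this domination it has a kernel $\tau_th_t$ with the stated bound. By density and separability, for a.e.\ $x$ the identity \eqref{hodge} holds simultaneously for all $\varphi\in W^{1,p}_{loc}(X)$ that are constant outside a bounded set. We may therefore apply it to functions depending on $x$.

\medskip

We begin with an estimate of order zero, valid for all $r<\pi/2$. The quotient used in its proof goes back to J\"ager and Kaul \cite{JK}.

\begin{prop}\label{zero}
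If $u$ is weakly $p$-harmonic, $B_{2R}\Subset\Omega$ and $Q\in Y$, then
$$\|d_Y(u,Q)\|_{L^\infty(B_R)}^p+R^p\fint_{B_R}g^p\le C\fint_{B_{2R}}d_Y(u,Q)^p,$$
where $C$ depends only on $p,N,kR^2$ and, if $\kappa=1$, on a lower bound for $\cos r$.
\end{prop}

\begin{proof}
Let $w=1$ if $\kappa=0$, and $w=1-\Phi_{P_0}\ge\cos r$ if $\kappa=1$. Use \eqref{EL} for $Q$ with the test function $w\eta$. If $\kappa=1$, add \eqref{EL} for $P_0$ with the test function $\Phi_Q\eta$. With $f=(\Phi_Q/w)^{1/2}$, the result is
$$\int g^pw\,\eta\le-\int\rho\,w^2\,\nabla f^2\cdot\nabla\eta .$$
The function $f$ is comparable to $d_Y(u,Q)$, and $|\nabla f|\le Cg$. Take $\eta=\zeta^pf_l^\beta$, where $\zeta\ge0$ is a cutoff, $\beta\ge0$ and $f_l=\min(\max(f,1/l),l)$. The term containing $\nabla f_l$ is nonpositive. Young's inequality therefore gives
$$\int\zeta^pf_l^\beta g^p\le C\int f_l^\beta f^p|\nabla\zeta|^p .$$
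The case $\beta=0$ is the energy bound. Since $|\nabla f|\le Cg$, Moser's iteration gives the $L^\infty$ bound.
\end{proof}

The main step is the following Bochner inequality. Let
$$a=I+(p-2)\,\Pi/g^2,$$
with $a=I$ where $g=0$. The eigenvalues of $a$ lie between $\min(1,p-1)$ and $\max(1,p-1)$. When $\kappa=0$ we set $\kappa r=0$.

\begin{prop}\label{boch}
There are $r_1,c,C>0$, depending only on $p$, such that the following holds. If $u$ is weakly $p$-harmonic and $\kappa r\le r_1$, then $V\in W^{1,2}_{loc}(\Omega)$ and $\kappa Vg\in L^2_{loc}(\Omega)$. For every Lipschitz function $\zeta$ with compact support in $\Omega$,
\begin{equation}\label{B}
\int V\,a\nabla V\cdot\nabla\zeta^2+c\int\zeta^2\big(|\nabla V|^2+\kappa V^2g^2\big)\le C\int V^2\big(k\zeta^2+\kappa r\,g\,|\zeta\nabla\zeta|\big).
\end{equation}
\end{prop}

Its proof requires three lemmas, for which we fix the following setting. Let $Z=Y$ if $\kappa=0$. If $\kappa=1$, let $Z$ be the Euclidean cone over $Y$, and identify $Y$ with its unit sphere. In both cases $Z$ is $\CAT(0)$ \cite[II.3.14]{BH}, the form $\Pi$ is unchanged when $u$ is viewed as a map into $Z$, and
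$$\Phi_Q=\tfrac12d_Z(u,Q)^2 .$$
We use this formula to define $\Phi_Q$ for all $Q\in Z$.

Fix an open set $\Omega'\Subset\Omega$. By Proposition \ref{zero}, $u$ is bounded near $\overline{\Omega'}$. Outside $\Omega'$ we contract $u$ to a point along geodesics of $Z$, using a Lipschitz cutoff. We may thus assume that $u:X\to Z$ is a bounded Sobolev map, constant outside a bounded set, which satisfies \eqref{EL} in $\Omega'$. We write
$$d=d(x,y),\qquad\delta=d_Z(u(x),u(y)),\qquad\bar g=g(x)+g(y).$$
Let $D_x:\R^n\to\R^{n+1}$ be the linear map $\xi\mapsto(\Pi(x)^{1/2}\xi,0)$. Thus $D_x^TD_x=\Pi(x)$ and $|D_x|=g(x)$.

The first lemma replaces $u$, as seen from the point $x$, by a map into Euclidean space.

\begin{lem}\label{model}
For a.e.\ $x$ there is a Sobolev map $v_x:X\to\R^{n+1}$, constant outside a bounded set and depending measurably on $x$, such that for a.e.\ $(x,y)$
\begin{gather}
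|v_x(y)|=\delta,\qquad|\nabla v_x(y)|\le g(y),\label{m1}\\
\nabla_x\frac{\delta^2}2=-D_x^T\,v_x(y),\qquad\nabla_y\frac{\delta^2}2=\nabla v_x(y)^T\,v_x(y).\label{m2}
\end{gather}
Moreover, $v_x(y)=D_x[y-x]+o(d)$ as $y\to x$ outside a set of density zero.
\end{lem}

\begin{proof}
Let $Q,Q'\in Z$ and $\lambda\ge0$, and put $F=\frac12d_Z(\cdot,Q')^2-\frac\lambda2d_Z(\cdot,Q)^2$. Let $P\in Z$, and write $q=d_Z(P,Q)$, $q'=d_Z(P,Q')$. By the first variation formula, the derivative of $F$ at $P$ in a unit direction $e$ is
$$\langle e,\lambda\log_PQ\rangle-\langle e,\log_PQ'\rangle .$$
The function $\langle e,\cdot\rangle$ is $1$-Lipschitz on the tangent cone at $P$, and the angle $\angle_P(Q,Q')$ is at most its comparison angle. Hence
\begin{equation}\label{slope}
(\lip F(P))^2\le q'^2+\lambda^2q^2-\lambda\big(q^2+q'^2-d_Z(Q,Q')^2\big).
\end{equation}
Here we passed from directional derivatives to $\lip F$ by integrating along geodesics, since the right side is continuous in $P$.

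Now let $Q,Q'$ belong to a countable dense subset of $u(X)$, and let $P=u(x)$. By (b), for a.e.\ $x$ we have $\nabla\Phi_Q(x)=-\Pi(x)^{1/2}\ell(Q)$ for a unique $\ell(Q)$ in the range of $\Pi(x)$. Moreover, $|\ell(Q)|\le q$, and $|\ell(Q')-\lambda\ell(Q)|^2$ is bounded by the right side of \eqref{slope}. This holds for rational $\lambda\ge0$, and hence for all $\lambda\ge0$. With $\sigma(Q)=(q^2-|\ell(Q)|^2)^{1/2}$, it reads
$$\lambda\big(q^2+q'^2-d_Z(Q,Q')^2-2\,\ell(Q)\cdot\ell(Q')\big)\le\sigma(Q')^2+\lambda^2\sigma(Q)^2 .$$
Optimizing in $\lambda$, we see that the bracket is at most $2\sigma(Q)\sigma(Q')$. This says exactly that $L_x=(\ell,\sigma)$ is a $1$-Lipschitz map into $\R^{n+1}$. It extends to the closure of $u(X)$, and
$$|L_x(Q)|=d_Z(u(x),Q),\qquad\nabla\Phi_Q(x)=-D_x^TL_x(Q).$$
Thus $v_x=L_x\circ u$ satisfies \eqref{m1} and \eqref{m2}.

For the last assertion, expand the inequality $|v_x(y)-L_x(Q)|^2\le d_Z(u(y),Q)^2$. By \eqref{diff}, this gives
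$$-v_x(y)\cdot L_x(Q)\le\Phi_Q(y)-\Phi_Q(x)=-D_x[y-x]\cdot L_x(Q)+o(d).$$
By a diagonal argument, one exceptional set of density zero serves for all $Q$ in the countable set. Let $(\xi,v)$ be a limit point of $([y-x]/d,\ v_x(y)/d)$. Then $|v|=|D_x\xi|$ by \eqref{diff}, and $(v-D_x\xi)\cdot L_x(Q)\ge0$ for all these $Q$. Suppose that $D_x\xi\ne0$. By \eqref{sup} applied to $-\xi$, the vector $L_x(Q)/|L_x(Q)|$ comes arbitrarily close to $D_x\xi/|D_x\xi|$. Hence $v\cdot D_x\xi\ge|D_x\xi|^2$. In all cases, therefore, $v=D_x\xi$.
\end{proof}

Let $S(x,y)=\nabla v_x(y)\,\tau_t(x,y)^T$, so that $|S(x,y)|\le e^{kt}g(y)$. We write $S$ for $S(x,y)$. If $F$ is Lipschitz and piecewise $C^1$, then \eqref{hodge} and \eqref{m2} give
\begin{equation}\label{grad}
\nabla_x\int F(\delta^2/2)\,h_t\,d\m(y)=\int F'(\delta^2/2)\,(S-D_x)^Tv_x(y)\,h_t\,d\m(y).
\end{equation}
We introduce
\begin{align*}
J&=\big(\rho(y)S-\rho(x)D_x\big)^Tv_x(y),\\
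G&=\bar g^{\,p-2}\big(|S-D_x|^2+|g(x)-g(y)|^2\big),\\
W&=G+\kappa\,\bar g^{\,p}\delta^2,
\end{align*}
with $G=0$ where $\bar g=0$. Either $g(x)$ and $g(y)$ differ by a factor of at most $2$, or $|g(x)-g(y)|\ge\bar g/3$. Considering these two cases, we find for small $t$
\begin{equation}\label{alg}
|V(x)-V(y)|^2\le CG,\qquad|J|\le C\delta\,\bar g^{\,(p-2)/2}G^{1/2},\qquad|J|\le C\delta\,\bar g^{\,p-1}.
\end{equation}
In double integrals, test functions and their gradients are evaluated at $x$.

\begin{lem}\label{two}
There are $r_1,c,C>0$, depending only on $p$, such that if $\kappa r\le r_1$ and $\zeta$ is Lipschitz with compact support in $\Omega'$, then as $t\to0$
\begin{equation}\label{twopt}
\iint\nabla\zeta^2\cdot J+c\iint\zeta^2W\le2kt\int\zeta^2g^p+C\kappa r\iint|\zeta\nabla\zeta|\,g(x)^{p-1}\delta^2+o(t).
\end{equation}
\end{lem}

\begin{proof}
Put $\eta=\zeta^2$. Let $\theta$ be a cutoff supported in $\Omega'$ and equal to $1$ near the support of $\eta$. We use the test function $\eta(x)\theta(y)h_t(x,y)$ twice. By (c), the terms containing $1-\theta$ or $\nabla\theta$ are $o(t)$.

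First apply \eqref{EL} in the variable $x$ with $Q=u(y)$, and integrate in $y$. By \eqref{m2}, and by \eqref{hodge} applied to $v_x$,
$$\iint\eta\Big(g(x)^p\big(1-\tfrac\kappa2\delta^2\big)-\rho(x)D_x:S(x,y)\Big)-\iint\rho(x)\,\nabla\eta\cdot D_x^Tv_x(y)\le o(t).$$
Next apply \eqref{EL} in the variable $y$ with $Q=u(x)$, and integrate in $x$. We write $\nabla_y(\delta^2/2)=-D_y^Tv_y(x)$ and apply \eqref{hodge} at the point $y$ to the function $\eta v_y$. The term in which the derivative falls on $\eta$ is
$$\rho(y)\,\nabla_y(\delta^2/2)\cdot\tau_t(y,x)\nabla\eta(x)=\rho(y)\,\nabla\eta(x)\cdot S(x,y)^Tv_x(y),$$
by the second formula in \eqref{m2}. Therefore
$$\iint\eta\Big(g(y)^p\big(1-\tfrac\kappa2\delta^2\big)-\rho(y)D_y:S(y,x)\Big)+\iint\rho(y)\,\nabla\eta\cdot S^Tv_x(y)\le o(t).$$
The sum of the two inequalities is
\begin{equation}\label{sum}
\iint\nabla\eta\cdot J+\iint\eta A\le\frac\kappa2\iint\eta\,\bar g^{\,p}\delta^2+o(t),
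\end{equation}
where $A=g(x)^p+g(y)^p-\rho(x)D_x:S(x,y)-\rho(y)D_y:S(y,x)$.

Let $b=g(x)g(y)-e^{-kt}D_x:S\ge0$. Since $|S(y,x)|\le e^{kt}g(x)$, we have
$$A\ge\big(g(x)^{p-1}-g(y)^{p-1}\big)\big(g(x)-g(y)\big)+\rho(x)\,b-(e^{kt}-1)\big(g(x)^p+g(y)^p\big).$$
The first term on the right is at least $c\,\bar g^{\,p-2}|g(x)-g(y)|^2$. If $g(x)<g(y)/2$, it is therefore at least $cG$. Otherwise $\rho(x)\ge c\,\bar g^{\,p-2}$, and we use
$$|e^{-kt}S-D_x|^2\le|g(x)-g(y)|^2+2b .$$
In both cases $A\ge cG-(kt+O(t^2))(g(x)^p+g(y)^p)$. With $T=\iint\eta\,\bar g^{\,p}\delta^2$, inequality \eqref{sum} becomes
\begin{equation}\label{sum2}
\iint\nabla\eta\cdot J+c\iint\eta G\le2kt\int\eta g^p+\frac\kappa2T+o(t).
\end{equation}
This proves the lemma if $\kappa=0$.

Let $\kappa=1$ and $r\le1$, and put $f(x)=\frac12\int\delta^2h_t\,d\m(y)$. We have $\eta(y)\le2\eta(x)+2\,\mathrm{Lip}(\zeta)^2d^2$. Also $\iint g(x)^p\delta^2d^2=o(t)$ by (c) and dominated convergence, because $u$ is bounded and approximately continuous a.e. By the symmetry of $\mu_t$, it follows that $T\le C\int\eta fg^p+o(t)$. Now apply \eqref{EL} with $Q=P_0$ and the test function $\eta f$. Since $|\nabla\Phi_{P_0}|\le rg$ and $1-\Phi_{P_0}\ge\frac12$, formula \eqref{grad} gives
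$$T\le Cr\iint\eta\,\bar g^{\,p-1}\delta\,|S-D_x|+Cr\iint|\zeta\nabla\zeta|\,g(x)^{p-1}\delta^2+o(t).$$
The first integral on the right is at most $T+\iint\eta G$. Hence, for small $r$,
$$T\le Cr\iint\eta G+Cr\iint|\zeta\nabla\zeta|\,g(x)^{p-1}\delta^2+o(t).$$
Adding this to \eqref{sum2}, we obtain \eqref{twopt} if $r\le r_1(p)$.
\end{proof}

We shall control $J$ by $G$ at those pairs where $\delta$ is at most a constant times $d\,\bar g$. The third lemma deals with the other pairs,
$$\cB=\{(x,y):\ \delta>16\,C_0\,d\,\bar g\}.$$
Such a pair can only occur where $g$ oscillates.

\begin{lem}\label{bad}
Let $K$ be compact, and let $\theta$ be a compactly supported Lipschitz function equal to $1$ near $K$. Then, with $C$ independent of $t$,
$$\iint_{\cB\cap(K\times X)}\delta\,\bar g^{\,p-1}\le C\sqrt t\ \cE_t(\theta V)+o(t).$$
\end{lem}

\begin{proof}
Let $b_R=(\cM_Rg)^p\,\mathbf 1_{\{\cM_Rg>8g\}}$. Suppose that $(x,y)\in\cB$ and $C_0d\le R\le1$. By \eqref{haj}, the larger of $\cM_Rg(x)$ and $\cM_Rg(y)$ is at least $\delta/(2C_0d)>8\bar g$. Consequently,
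\begin{equation}\label{b1}
\delta\,\bar g^{\,p-1}\le CR\,\big(b_R(x)+b_R(y)\big).
\end{equation}

Consider a ball $B_R$, and let $\lambda^{p/2}$ be the mean of $V$ on $B_{2R}$. At points of $B_R$ where $\cM_Rg>4\lambda$, we have $\cM_Rg\le2\cM_R\big((g-2\lambda)_+\big)$. Note that $(g-2\lambda)_+^p\le C|V-\lambda^{p/2}|^2$. At points where $8g<\cM_Rg\le4\lambda$, we have $g<\lambda/2$, and hence $b_R\le C|V-\lambda^{p/2}|^2$. The maximal theorem in $L^p$ and the lower bound for the heat kernel give
$$\int_{B_R}b_R\le C\int_{B_{2R}}|V-\lambda^{p/2}|^2\le C\int_{B_{2R}\times B_{2R}}|V(x)-V(y)|^2\,d\mu_{R^2}.$$
We sum over a cover of the $R$-neighborhood $K_R$ of $K$ with bounded overlap. If $R_0$ is small and $\sqrt t\le R\le R_0$, we obtain
\begin{equation}\label{b2}
\int_{K_R}b_R\le C\,\cE_{R^2}(\theta V)\le C\,\frac{R^2}t\,\cE_t(\theta V).
\end{equation}

Split $K\times X$ into the sets $\{d\le\sqrt t\}$ and $\{2^{j-1}\sqrt t<d\le2^j\sqrt t\}$, $j\ge1$. Both marginals of the restriction of $\mu_t$ to the $j$-th set are at most $Ce^{-c4^j}\m$. We use \eqref{b1} and \eqref{b2} with $R=C_02^j\sqrt t$, as long as $R\le R_0$. The resulting sum is at most $C\sqrt t\,\cE_t(\theta V)\sum_j8^je^{-c4^j}$. On the remaining pairs $d$ is bounded below, and they contribute $o(t)$ because $\delta$ is bounded.
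\end{proof}

\begin{proof}[Proof of Proposition \ref{boch}]
The constants in Steps 1--3 may depend on $u$ and on the cutoffs, but not on $t$. The constants in \eqref{B} will come from \eqref{twopt} and \eqref{alg} only.

\smallskip
\emph{Step 1: bounds.} By \eqref{alg}, the definition of $\cB$ and the boundedness of $\delta$,
\begin{equation}\label{split}
|J|+\kappa\,\bar g^{\,p-1}\delta^2\le C\,W^{1/2}\,d\,\bar g^{\,p/2}+C\,\delta\,\bar g^{\,p-1}\mathbf 1_\cB .
\end{equation}
Also $\iint d^2\bar g^{\,p}\le Ct$. Let $\theta$ be a cutoff in $\Omega'$ equal to $1$ near the support of $\zeta$. Lemmas \ref{two} and \ref{bad} and Young's inequality give
$$\iint\zeta^2W\le Ct+C\sqrt t\,\cE_t(\theta V).$$
On the other hand, $\cE_t(\zeta V)\le C\iint\zeta^2W+Ct$ by \eqref{alg}. We start from the trivial bound $\cE_t(\theta V)\le C$. The two inequalities give $\cE_t(\zeta V)\le C\sqrt t$ for every cutoff $\zeta$. Using them once more gives $\cE_t(\zeta V)\le Ct$. Hence $V\in W^{1,2}_{loc}(\Omega')$, and for every compact $K\subset\Omega'$
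\begin{equation}\label{bounds}
\iint_{K\times X}W\le Ct,\qquad\iint_{\cB\cap(K\times X)}\delta\,\bar g^{\,p-1}=o(t).
\end{equation}

\smallskip
\emph{Step 2: limits as $t\to0$.} We work on $K\times X$ with the finite measures $\mu_t$. We write $\alpha_t\approx\beta_t$ if $\mu_t\{|\alpha_t-\beta_t|>\varepsilon\}\to0$ for every $\varepsilon>0$. Uniform integrability refers to the same measures. If $\alpha_t\approx\beta_t$ and both are uniformly integrable, then $\iint|\alpha_t-\beta_t|\to0$.

By (c), all moments of $d/\sqrt t$ are bounded, whether $x$ or $y$ is held fixed. Since $g^p\in L^1$, the family $d^2\bar g^{\,p}/t$ is uniformly integrable. By \eqref{split}, \eqref{bounds} and the Cauchy--Schwarz inequality, so are $J/t$ and $\kappa\bar g^{\,p-1}\delta^2/t$.

Put $z=[y-x]/\sqrt t$, so that $|z|\le Cd/\sqrt t$. From (b), (c) and Lemma \ref{model} we get
\begin{equation}\label{approx}
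g(y)\approx g(x),\qquad\frac{\varphi(y)-\varphi(x)}{\sqrt t}\approx\nabla\varphi(x)\cdot z,\qquad\frac{v_x(y)}{\sqrt t}\approx D_xz
\end{equation}
for $\varphi\in W^{1,2}_{loc}(\Omega')$. In particular, $\delta^2/t\approx z\cdot\Pi(x)z$. Since $|S-D_x|\le C\bar g$, estimate \eqref{bounds} gives $S\approx D_x$. Polarizing \eqref{carre} for the components of the charts $\psi$, we find
\begin{equation}\label{cov}
\int z\otimes z\ h_t(x,y)\,d\m(y)\longrightarrow2I\qquad\text{boundedly and in measure in }x .
\end{equation}
Thus, if $\alpha_t\approx z\cdot A(x)z$ with $A\ge0$, and $\alpha_t\ge0$, then $\liminf\iint\alpha_t\ge2\int\tr A$. If $\alpha_t$ is also uniformly integrable, then $\iint\alpha_t\to2\int\tr A$. Both statements follow by first restricting $x$ to sets on which $A$ is bounded. With \eqref{alg} we obtain
\begin{align}
\liminf_{t\to0}\frac1t\iint\zeta^2W&\ge c(p)\int\zeta^2\big(|\nabla V|^2+\kappa V^2g^2\big),\label{l1}\\
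\lim_{t\to0}\frac\kappa t\iint|\zeta\nabla\zeta|\,g(x)^{p-1}\delta^2&=2\kappa\int|\zeta\nabla\zeta|\,V^2g.\label{l2}
\end{align}
In particular, $\kappa Vg\in L^2_{loc}(\Omega')$.

\smallskip
\emph{Step 3: the limit of $J/t$.} Suppose that $\Delta\zeta\in L^2$, and put $\eta=\zeta^2$. We claim that
\begin{equation}\label{l3}
\lim_{t\to0}\frac1t\iint\nabla\eta\cdot J=\frac4p\int V\,a\nabla V\cdot\nabla\eta .
\end{equation}
Let $\chi=\chi_0(V(x))$, where $\chi_0$ is Lipschitz, $0\le\chi_0\le1$, and $\chi_0$ has compact support in $(0,\infty)$. For values of $V$ near this support, $\rho$ and $g^2$ agree with Lipschitz functions of $V$, so we may treat them as elements of $W^{1,2}_{loc}$. For $L>0$ write
$$\chi\,\mathbf 1_{\{\delta<L\sqrt t\}}\,\frac Jt=J_1+J_2,$$
where
\begin{align*}
J_1&=\chi\,\mathbf 1_{\{\delta<L\sqrt t\}}\,\rho(x)\,\frac{(S-D_x)^Tv_x(y)}t,\\
J_2&=\chi\,\mathbf 1_{\{\delta<L\sqrt t\}}\,\frac{\rho(y)-\rho(x)}{\sqrt t}\ \frac{S^Tv_x(y)}{\sqrt t}.
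\end{align*}
We let first $t\to0$ and then $L\to\infty$. Since $g$ is bounded where $\chi\neq0$, the $\mu_t$-measure of $\{\chi\ne0,\ \delta\ge L\sqrt t\}$ tends to zero in this double limit. As $J/t$ is uniformly integrable, the indicator function does not affect the limit.

On $\{\chi\ne0\}$, the quotient $|S-D_x|/\sqrt t$ is bounded in $L^{\min(p,2)}(\mu_t)$ by \eqref{bounds}. For $p\ge2$ this holds because $\bar g$ is bounded below there. For $p<2$ it holds because the $p$-th power of the quotient is at most $G/t+\bar g^{\,p}$. Hence, for fixed $L$, $J_1$ is uniformly integrable, and therefore so is $J_2$. By \eqref{approx} and $S\approx D_x$,
$$J_2\approx\chi\,\mathbf 1_{\{\delta<L\sqrt t\}}\,(\nabla\rho(x)\cdot z)\,\Pi(x)z .$$
The right side is uniformly integrable even without the indicator function. So \eqref{cov} shows that, in the double limit,
$$\iint\nabla\eta\cdot J_2\longrightarrow2\int\chi\,\nabla\eta\cdot\Pi\nabla\rho .$$

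For $J_1$, let $f_{t,L}(x)=\frac12\int\min(\delta^2/t,L^2)\,h_t\,d\m(y)$. By \eqref{grad},
$$\iint\nabla\eta\cdot J_1=\int\chi\rho\,\nabla\eta\cdot\nabla f_{t,L}=-\int f_{t,L}\,\Div(\chi\rho\nabla\eta).$$
The divergence is in $L^2$ and vanishes a.e.\ where $\chi=0$. For fixed $L$, the difference
$$f_{t,L}-\frac12\int\min(z\cdot\Pi z,L^2)\,h_t\,d\m(y)$$
is bounded and tends to zero in measure. On $\{\chi\ne0\}$, removing the truncation in the last integral causes an error which tends to zero as $L\to\infty$, uniformly in $x$ and $t$. By \eqref{cov}, in the double limit,
$$\iint\nabla\eta\cdot J_1\longrightarrow-\int g^2\,\Div(\chi\rho\nabla\eta)=\int\chi\rho\,\nabla\eta\cdot\nabla g^2 .$$

Since $\rho\nabla g^2+2\Pi\nabla\rho=\frac4pV\,a\nabla V$ on $\{V>0\}$, we have proved \eqref{l3} with the factor $\chi$ inserted on both sides. Finally, \eqref{split}, \eqref{bounds} and $g(y)\approx g(x)$ give
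$$\limsup_{t\to0}\frac1t\iint_{K\times X}(1-\chi)|J|\le C\Big(\int_K(1-\chi)\,g^p\Big)^{1/2},$$
with $C$ independent of $\chi$. The right side tends to zero as $\chi_0\uparrow1$ on $(0,\infty)$. This proves \eqref{l3}.

\smallskip
\emph{Step 4: conclusion.} Divide \eqref{twopt} by $t$ and use \eqref{l1}, \eqref{l2} and \eqref{l3}. This gives \eqref{B} when $\Delta\zeta\in L^2$. A general Lipschitz $\zeta$ is approximated by $\theta H_s\zeta$, where $\theta$ is a cutoff with bounded Laplacian \cite{MN} equal to $1$ on the support of $\zeta$. These functions are uniformly Lipschitz and converge to $\zeta$ in $W^{1,2}$ as $s\to0$, so \eqref{B} passes to the limit. Since $\Omega'$ was arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By scaling we take $R=1$, and we assume $\kappa r\le\min(r_1,1)$. Let $V_l=\min(\max(V,1/l),l)$ and $\varphi=V_l^\beta$, where $l>1$ and $\beta\ge0$.

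We first check that $\zeta$ may be replaced by $\zeta\varphi$ in \eqref{B}. For this purpose we may cut off $V$ away from the support of $\zeta$, so that $V\in W^{1,2}(X)$. The functions $H_s\varphi$ are Lipschitz and uniformly bounded, and $H_s\varphi-\varphi\to0$ in $W^{1,2}$. If $V(x)>L\ge2l$ and $\varphi(y)\ne\varphi(x)$, then $V(y)<l$. Hence, whenever $V(x)>L$,
$$V(x)\,|\varphi(y)-\varphi(x)|\le2\,l^\beta\,|V(y)-V(x)| .$$
By \eqref{carre} and the inequality stated after it,
$$\limsup_{s\to0}\int_{\{V>L\}}V^2|\nabla H_s\varphi|^2\le C\,l^{2\beta}\int_{\{V>L\}}|\nabla V|^2 ,$$
and the right side tends to zero as $L\to\infty$. Thus $V\nabla H_s\varphi\to V\nabla\varphi$ in $L^2$. Since $\nabla V$ and $\kappa Vg$ are locally in $L^2$, we can use $\zeta H_s\varphi$ in \eqref{B} and let $s\to0$.

We have $V=V_l$ wherever $\nabla V_l\neq0$. The terms containing $\nabla\varphi$ therefore contribute at least $c\beta\int\zeta^2\varphi^2|\nabla V_l|^2$ to the left side of \eqref{B}, and at most $C\kappa r\beta\int\zeta^2\varphi^2Vg\,|\nabla V_l|$ to the right side. Young's inequality gives
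\begin{equation}\label{moser}
\int\zeta^2\varphi^2\big(|\nabla V|^2+\kappa V^2g^2\big)\le C\int\varphi^2V^2\big(|\nabla\zeta|^2+k\zeta^2\big)+C_1\beta\kappa r^2\int\zeta^2\varphi^2V^2g^2,
\end{equation}
where $C$ and $C_1$ depend only on $p$. All these integrals are finite, and $|\nabla(\varphi V)|\le(1+\beta)\varphi|\nabla V|$. If $\kappa=0$, Moser's iteration now gives
\begin{equation}\label{fin}
\|V\|_{L^\infty(B_1)}^2\le C\fint_{B_2}V^2 .
\end{equation}

If $\kappa=1$, choose $r_0\le\min(r_1,1)$ with $2N_*C_1r_0^2\le1$. For $\beta\le2N_*$, the last term of \eqref{moser} is absorbed by the left side. Finitely many steps of the iteration, followed by Proposition \ref{zero}, give
$$\Big(\fint_{B_{3/2}}g^{2N_*}\Big)^{1/(2N_*)}\le C\Big(\fint_{B_2}g^p\Big)^{1/p}\le C .$$
So $g^2$ is a potential bounded in $L^{N_*}(B_{3/2})$, and $N_*>N_*/2$. Moser's iteration for such potentials applies to \eqref{moser} for all $\beta$, and gives \eqref{fin} again.

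This is the first inequality of \eqref{main}, and the second is contained in Proposition \ref{zero}. By \eqref{haj}, the map $u$ has a locally Lipschitz representative.
\end{proof}

\section{Energy minimizing maps and the optimal radius}

We now show that minimizers satisfy \eqref{EL}, so that Theorem \ref{T1} applies to them. We then prove Theorem \ref{T2}. In this section the radius $r<\pi/2$ is arbitrary.

\begin{prop}\label{minim}
Every minimizing map $u\in W^{1,p}_{loc}(\Omega,Y)$ is weakly $p$-harmonic. If the domain is a Riemannian manifold, it is stationary.
\end{prop}

\begin{proof}
Let $\sn\ell=\ell$ if $\kappa=0$, and $\sn\ell=\sin\ell$ if $\kappa=1$. Fix $Q$ and $\eta$ as in \eqref{EL}, and put $\ell=d_Y(u,Q)$. If $\kappa=1$, then $\ell\le2r<\pi$. Move $u(x)$ toward $Q$ along the geodesic, with its distance to $Q$ following the equation $\dot\ell=-\sn\ell$, for the time $s\eta(x)$, where $s\ge0$. Call the resulting point $u_s(x)$, and put $\ell_s=d_Y(u_s,Q)$. Since $Y$ is convex and $\ell|\nabla\eta|\in L^p$, the map $u_s$ is an admissible competitor.

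Both $\nabla u$ and $\nabla u_s$ vanish a.e.\ on $\{\ell=0\}$. Elsewhere put $\lambda_s=\sn\ell_s/\sn\ell$. The differential equation gives
$$\nabla\ell_s=\lambda_s\big(\nabla\ell-s\sn\ell\,\nabla\eta\big),\qquad\partial_s\lambda_s\big|_{s=0}=-\eta\,(1-\kappa\Phi_Q).$$
Compare the triangle with vertices $Q,u(x),u(y)$ to a triangle in the model plane, whose metric is $d\ell^2+\sn^2\ell\,d\vartheta^2$. Letting $y\to x$ and using \eqref{diff}, we find that the form $\Pi_s$ of $u_s$ satisfies
$$\Pi_s\le\nabla\ell_s\otimes\nabla\ell_s+\lambda_s^2\big(\Pi-\nabla\ell\otimes\nabla\ell\big).$$
Taking traces and using $\nabla\Phi_Q=\sn\ell\,\nabla\ell$, we get
$$|\nabla u_s|^p\le\lambda_s^p\big(g^2-2s\,\nabla\Phi_Q\cdot\nabla\eta+s^2\sn^2\ell\,|\nabla\eta|^2\big)^{p/2},$$
with equality at $s=0$. For $0\le s\le1$, the $s$-derivative of the right side is dominated by $C(g+\ell|\nabla\eta|)^p$. We integrate over the support of $\eta$ and differentiate at $s=0$. By minimality the derivative is nonnegative, and this is \eqref{EL}.

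On a manifold, the composition of $u$ with a compactly supported flow is also a competitor. Hence $u$ is stationary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $m=\dim M$ and fix $x_0\in M$. A neighborhood of $x_0$ is isometric to an open subset of a closed Riemannian manifold, so the results of Section 2 apply with $N=m$. We use normal coordinates centered at $x_0$, and we claim that
\begin{equation}\label{dens}
\Theta(R):=R^{p-m}\int_{B_R}g^p\longrightarrow0\qquad\text{as }R\to0 .
\end{equation}
This is clear if $p\ge m$, so let $p<m$. By Proposition \ref{zero}, $\Theta$ is bounded.

The form $\Pi$ transforms as a tensor under diffeomorphisms. Stationarity therefore means that
$$\int\big(g^p\Div\xi-p\,\rho\,\Pi:\nabla\xi\big)=0$$
for all smooth vector fields $\xi$ with compact support. Define $e\in[0,1]$ by $\Pi(\nu,\nu)=e^2g^2$, where $\nu$ is the radial unit vector. Radial fields $\xi$ give the usual monotonicity formula
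$$\Theta'(R)\ge pR^{p-m}\int_{\partial B_R}g^pe^2-C\,\Theta(R)$$
for a.e.\ small $R$. Since $\Theta$ is bounded, $|x|^{p-m}g^pe^2$ is integrable near $x_0$. Hence
\begin{equation}\label{rad}
R^{p-m}\int_{B_{2R}}g^pe^2\longrightarrow0 .
\end{equation}

Now use \eqref{EL} with $Q=P_0$ and a radial cutoff between $B_R$ and $B_{2R}$. We have $1-\Phi_{P_0}\ge\cos r>0$ and $|\partial_\nu\Phi_{P_0}|\le eg$. With $p'=p/(p-1)$, we obtain
$$\Theta(R)\le CR^{p-m-1}\int_{B_{2R}}g^{p-1}e\le C\Big(R^{p-m}\int_{B_{2R}}g^pe^{p'}\Big)^{1/p'}.$$
For every $\varepsilon>0$ we have $e^{p'}\le\varepsilon+C_\varepsilon e^2$. By \eqref{rad} and the boundedness of $\Theta$, it follows that $\limsup_{R\to0}\Theta(R)\le C\varepsilon^{1/p'}$. This proves \eqref{dens}.

By \eqref{haj} and the maximal theorem, for each small $R$ there is $Q_R\in Y$ with
$$\fint_{B_{2R}}d_Y(u,Q_R)^p\le C\,\Theta(CR).$$
Proposition \ref{zero} and \eqref{dens} now show that, for some $R>0$, $u$ maps almost all of $B_R$ into the closed ball of $Y$ with center $Q_R$ and radius $r_0(p,m)$. Since $Y$ is itself a complete $\CAT(1)$ space, Theorem \ref{T1} applies to $u$ on $B_R$. Thus $u$ is Lipschitz near $x_0$. By Proposition \ref{minim}, this covers minimizing maps as well.
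\end{proof}

\end{document}
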